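\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\title{Arithmeticity of the Krammer and Lawrence representations at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theoint}{Theorem}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\KK{\mathbb{K}}
\def\LL{\mathbb{L}}
\def\OO{\mathcal{O}}
\def\MM{\mathcal{M}}
\def\vac{\mathbf{o}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We show that the Krammer representation of the braid group $B_n$ has arithmetic image when $q$ is a root of unity of order $d\geq 3$, $t$ is any algebraic number outside an explicit finite set, and $n\geq 4d+3$. We prove a corresponding statement for the Lawrence representations of every degree $m$, that is, for the monodromy of $m$-dimensional Selberg integrals. When $t$ is a root of unity of large order it suffices that $n\geq 2d+5$, whatever the value of $m$. The case $m=1$ is Venkataramana's theorem on the Burau representation. As an application, the Jones representations with a fixed second row have arithmetic image at roots of unity of order at least $3$, for $n$ large.

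\section{Introduction}

The Krammer representation of $B_n$ depends on two parameters $q$ and $t$. When they are algebraically independent it is faithful, by the theorems of Bigelow and Krammer \cite{Big,Kra}, and Marin proved that its image is Zariski-dense in the general linear group \cite{Mar}. It is the second term of a series of representations due to Lawrence \cite{Law}, whose first term is the Burau representation. The $m$-th term is the monodromy of the integrals
$$
\int \prod_{a,i}(u_a-z_i)^{\alpha}\prod_{a<b}(u_a-u_b)^{\beta}\,du_1\cdots du_m ,
$$
or of the $\mathfrak{sl}_2$ Knizhnik--Zamolodchikov equation.

For rational exponents the parameters are roots of unity, and the image lies in the integral points of a unitary group. Zariski density does not say whether it has finite index there. For $m=1$ this question has a long history. A'Campo treated $q=-1$ \cite{AC}. The work of Deligne--Mostow and McMullen gives non-arithmetic examples with few strands \cite{DM,McM}. Venkataramana proved that the image is arithmetic when $q$ has order $d$ and $n>2d$ \cite{Ven}, and extended this to the Gassner representation \cite{Ven2}.

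For $m\geq2$ there are results on unitarity \cite{Bud}, irreducibility \cite{LW,JK}, density \cite{Mar,Sto,Kup} and discreteness \cite{Sch}. To our knowledge, arithmeticity in the full unitary group has not been established for any infinite family of these representations. We establish it here in every degree $m$.

Two ideas come from \cite{Ven}: a block of $d$ strands carries an invariant null vector, and a group containing enough unipotent elements is arithmetic. The unipotent elements given by such a block have rank one for $m=1$, but their rank grows like $n^{m-1}$ in general. The main step is to produce elements of rank two. We do so in two ways, by Brunnian braids of blocks and by separating the eigenvalues of commuting twists.

Section 2 fixes notation and states the results. Section 3 describes the model of the representations that we use. Section 4 gives an arithmeticity criterion (Theorem A). Sections 5 and 6 contain the two constructions (Theorems B and C).

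\section{Notation and statement of the results}

\subsection{The representations}
Let $M$ be the free $\Z[q^{\pm1},t^{\pm1}]$-module with basis $e_0,e_1,\dots$, graded by the weight $|e_j|=j$. Put $[j]=1+t+\dots+t^{j-1}$. The generator $\sigma_a$ of $B_n$ acts on the factors $a$ and $a+1$ of $M^{\otimes n}$ by
\begin{equation}\label{R}
e_i\otimes e_j\ \longmapsto\ \sum_{k=0}^{i}q^{i-k}\,t^{(i-k)(j+k)-jk}\,\frac{[j+k]!}{[j]!\,[k]!}\,\prod_{b=0}^{k-1}(1-qt^{j+b})\ e_{j+k}\otimes e_{i-k}.
\end{equation}
This is the $R$-matrix of Jackson and Kerler \cite{JK} after a diagonal change of basis. If $s$ is their highest weight and $v$ their quantum parameter, then $q=s^{-2}$ and $t=v^2$.

Define an operator $E$ on the tensor powers of $M$ by
$$
Ee_0=0,\qquad Ee_{j+1}=e_{j},\qquad E(x\otimes y)=t^{-|y|}Ex\otimes y+x\otimes Ey .
$$
Let $W_{n,m}$ be the part of weight $m$ of $M^{\otimes n}$. The \emph{Lawrence representation of degree $m$} is
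$$
V_{n,m}=W_{n,m}\cap\ker E,\qquad \text{of rank }\binom{n+m-2}{m}.
$$
For its identification with the homological construction, see \cite{Koh,Martel}. The reduced Burau representation is $V_{n,1}$. The Krammer representation is $V_{n,2}$ \cite{JK}, normalized so that the generators have eigenvalues $1$, $-q$ and $q^2t$. Other integral forms have the same character, and so give the same specialization whenever it is irreducible.

\subsection{Arithmetic images}
In the statements below, $m\geq 2$, $q$ is a root of unity of order $d\geq3$, and $t$ is a nonzero algebraic number. Let $K=\Q(q,t)$. Let $\OO$ be the integral closure of $\Z[q,t^{\pm1}]$ in $K$, which is a ring of $S$-integers.

We speak of the \emph{unitary case} if some automorphism of $K$ inverts both $q$ and $t$, and of the \emph{linear case} otherwise. If $t$ is a root of unity we are in the unitary case.

\begin{definition}
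Let $L$ be a $K[B_n]$-module with an invariant $\OO$-lattice. In the linear case put $G=SL(L)$. In the unitary case, require $L$ to carry an invariant nondegenerate Hermitian form and put $G=SU(L)$. We say that $L$ has \emph{arithmetic image} if the image of $B_n$ contains a subgroup of finite index of the stabilizer of the lattice in $G$.
\end{definition}

\subsection{Results}
The first theorem has a bound on $n$ that does not involve $m$.

\begin{theoint}\label{t1}
Let $t$ be a root of unity such that $t^d$ has order greater than $m^4$. If $n\geq 2d+5$, then $V_{n,m}$ is absolutely irreducible and has arithmetic image.
\end{theoint}

The second allows every $t\neq\pm1$. Then $V_{n,m}$ may be reducible, and we single out a composition factor. A \emph{cabled Brunnian braid} is obtained from a pure braid on $2m$ strands, which becomes trivial when any one strand is removed, by replacing each strand with $d$ parallel ones. We view it in $B_{2md}\subset B_n$.

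\begin{theoint}\label{t2}
Let $t\neq\pm1$ and $n\geq 2md+3$. Exactly one composition factor $L_{n,m}$ of $V_{n,m}$ is acted on nontrivially by some cabled Brunnian braid. It is absolutely irreducible and has arithmetic image.
\end{theoint}

Proposition \ref{irr} gives explicit conditions under which $L_{n,m}=V_{n,m}$. For $m=2$ the outcome is the following.

\begin{theoint}\label{t3}
Let $n\geq4d+3$ and $t\notin\{\pm1,\ \pm q^{-1},\ q^{-2},\ q^{-n},\ \pm q^{-n/2}\}$. Then the Krammer representation of $B_n$ at $(q,t)$ has arithmetic image.
\end{theoint}

For example, if $q=e^{2\pi i/3}$ and $t=2$, the image of $B_{15}$ contains a subgroup of finite index of $SL_{105}(\Z[q,\frac12])$.

\subsection{Consequences}
The value $t=q^{-1}$ corresponds to the Jones representations.

\begin{theoint}\label{t4}
If $n\geq 2md+3$, the simple module $D^{(n-m,m)}$ of the Hecke algebra at $q$ has arithmetic image.
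\end{theoint}

In all these cases the Zariski closure of the image contains $SL$. So the density theorem of \cite{Mar} in type $A$ persists at these parameters, up to scalars. Faithfulness is lost: the group $G$ has rank at least two over its field of definition, so the part of the image lying in $G$ has property (T).

With $d=3$, Theorem \ref{t1} shows that the single group $B_{11}$ has arithmetic Lawrence representations of every degree $m\geq2$.

\subsection{Discussion of the hypotheses}
The values $t=\pm1$ are excluded because the representation is then built from symmetric and exterior powers of Burau representations. We do not claim that the bounds on $n$ are optimal. Both constructions need $q$ to be a root of unity. Neither applies to the unitary representations of topological quantum field theory, whose images contain no nontrivial unipotent element.

\section{The tensor model}

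\subsection{The operators $E$ and $F$}
We write $\vac$ for any tensor power of $e_0$, and call a vector \emph{singular} if $E$ kills it. A vector $\sum x_j\otimes e_j$ is singular exactly when $x_{j+1}=-t^{-j}Ex_j$ for all $j$. Taking the component $x_0$ therefore gives an isomorphism of $B_{n-1}$-modules
\begin{equation}\label{proj}
V_{n,m}\simeq W_{n-1,m},
\end{equation}
valid after any specialization. Define $F$ by
$$
Fe_j=t^{-j}[j+1](1-qt^j)\,e_{j+1},\qquad F(x\otimes y)=Fx\otimes y+q^kt^{|x|}x\otimes Fy\quad(x\in M^{\otimes k}).
$$
The divided powers $F^{(j)}=F^j/[j]!$ have coefficients in $\Z[q^{\pm1},t^{\pm1}]$.

We use the following standard facts. The first three express the quantum group structure \cite{JK}. The last follows from the intersection pairing on the homological model \cite{Law,Koh,Martel}.

\begin{enumerate}
\item[(F1)] $E$ and the $F^{(j)}$ commute with $B_n$. On $W_{n,j}$ one has $EF-FE=t^{-j}-q^nt^j$. Hence, for $w\in V_{n,a}$,
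$$EF^{(i+1)}w=t^{-a-i}(1-q^nt^{2a+i})F^{(i)}w .$$
\item[(F2)] The positive crossing of a block of $k$ strands with a block of $l$ strands acts on homogeneous vectors by
$$x\otimes y\ \longmapsto\ q^{l|x|}t^{|x||y|}\,y\otimes x+\sum_{j\geq1}\kappa_j\,F^{(j)}y\otimes E^jx ,$$
where the $\kappa_j$ are monomials in $q$ and $t$. If $|x|=1$ and $|y|=0$, then $\kappa_1=1$.
\item[(F3)] Over the field of rational functions in $q$ and $t$, $W_{n,m}=\bigoplus_j F^{m-j}V_{n,j}$. The full twist acts on $V_{n,j}$ by $q^{nj}t^{j(j-1)}$. The generator $\sigma_1$ acts on the line $V_{2,j}$ by $\mu_j=(-q)^jt^{j(j-1)/2}$.
\item[(F4)] The dual of $V_{n,m}(q,t)$ has the same character as $V_{n,m}(q^{-1},t^{-1})$.
\end{enumerate}

\subsection{A symmetric form}
Call a specialization \emph{regular} if $[j](1-qt^{j-1})\neq0$ for $1\leq j\leq m$. In the rest of this section we assume regularity and consider only weights at most $m$.

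There is a unique diagonal bilinear form on $M$ for which $(e_0|e_0)=1$ and $E$ is adjoint to $F$. It is nondegenerate. Extend it to tensor powers by
$$
(x\otimes y\,|\,x'\otimes y')=q^{-k|y|}t^{-|x||y|}(x|x')(y|y')\qquad(x,x'\in M^{\otimes k}).
$$
Then $E$ and $F$ remain adjoint. For generic parameters, $\sigma_1$ acts by scalars on the mutually orthogonal lines $F^iV_{2,j}$. So every $\sigma_a$ is self-adjoint.

\begin{lemma}\label{split}
Let $1\leq j\leq m$, and suppose that $q^nt^i\neq1$ for $j-1\leq i\leq 2j-2$. Then $W_{n,j}$ is the orthogonal direct sum of $V_{n,j}$ and $FW_{n,j-1}$. Every nonzero vector of the form $z\otimes e_0$ or $e_0\otimes z$ has a nonzero component in $V_{n,j}$.
\end{lemma}

\begin{proof}
The subspace $V_{n,j}$ is the orthogonal of $FW_{n,j-1}$. The characteristic polynomial of $EF$ on $W_{n,j-1}$ can be computed generically from (F1) and (F3). Its roots are the numbers $t^{1-j}[j-a](1-q^nt^{j-1+a})$ for $0\leq a<j$. These are nonzero, so the sum is direct.

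By regularity, $F$ raises by one the largest weight occurring in the last tensor factor of a nonzero vector. Hence $z\otimes e_0$ is not in the image of $F$. The same argument applies to the first factor.
\end{proof}

\subsection{Irreducibility}

\begin{proposition}\label{irr}
Suppose that the specialization is regular, that $\mu_0,\dots,\mu_m$ are distinct, and that $q^nt^i\neq1$ for $m-1\leq i\leq2m-2$. Then $V_{n,m}$ is absolutely irreducible.
\end{proposition}

\begin{proof}
Let $w_j$ span $V_{2,j}$. All its coordinates are nonzero. For $j\leq i\leq m$ we have
$$(F^{i-j}w_j\,|\,e_0\otimes e_i)=(w_j\,|\,e_0\otimes e_j)\neq0 .$$
So the $F^{i-j}w_j$ form an orthogonal eigenbasis of $W_{2,i}$ with distinct eigenvalues, and $e_0\otimes e_i$ has a nonzero component on each of them. It therefore generates $W_{2,i}$ under $\sigma_1$.

Applying this to successive pairs of strands shows that $\vac\otimes e_m$ generates $W_{n-1,m}$. By \eqref{proj}, $w=\vac\otimes w_m$ generates $V_{n,m}$.

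The form is nondegenerate on $V_{n,m}$ by Lemma \ref{split}, and the generators are self-adjoint. Hence a nonzero submodule cannot be orthogonal to $w$. But $w$ spans the $\mu_m$-eigenspace of the diagonalizable self-adjoint operator $\sigma_{n-1}$. The submodule thus contains $w$.
\end{proof}

\section{An arithmeticity criterion}

\subsection{Eichler transformations}
Let $K_0$ be a number field. Let $\KK$ be either a quadratic extension of $K_0$ or $K_0\times K_0$, with its involution. Let $\OO_\KK$ be the ring of elements of $\KK$ that are integral outside a fixed finite set of places of $K_0$.

Let $\LL$ be a free $\KK$-module with a nondegenerate Hermitian form $\la\ ,\ \ra$. Let $\Gamma\subset U(\LL)$ preserve an $\OO_\KK$-lattice. When $\KK=K_0\times K_0$ we have $\LL=L\oplus L^*$ and $SU(\LL)=SL(L)$, so this setting covers both cases of Section 2.2.

A \emph{hyperbolic pair} is a pair $H=(x,x^*)$ of isotropic vectors with $\la x,x^*\ra$ invertible. We also write $H$ for its span. Let $U(x)$ be the unipotent radical of the stabilizer of $\KK x$. An element $g\in U(x)$ acts on $x^\perp$ by $y\mapsto y+\la y,w\ra x$. The map $p_x(g)=w$ is a homomorphism onto $x^\perp/\KK x$, and its kernel consists of the transvections along $x$.

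If $x$ and $y$ belong to orthogonal hyperbolic pairs, the \emph{Eichler transformation}
$$
\varepsilon(x,y;a)=1+a\la\,\cdot\,,y\ra x-\bar a\la\,\cdot\,,x\ra y
$$
lies in $U(x)\cap U(y)$. Its images under $p_x$ and $p_y$ are $\bar ay$ and $-ax$.

Put
$$
\MM(x)=\{w\in x^\perp\ :\ p_x(\Gamma\cap U(x))\text{ contains the image of } N\OO_\KK w\ \text{for some integer }N\geq1\}.
$$
This is a $\KK$-submodule containing $x$, and $\gamma\MM(x)=\MM(\gamma x)$ for $\gamma\in\Gamma$.

\begin{definition}
Two orthogonal hyperbolic pairs $H=(x,x^*)$ and $H'=(y,y^*)$ are \emph{linked} if $H'\subset\MM(x)\cap\MM(x^*)$ and $H\subset\MM(y)\cap\MM(y^*)$.
\end{definition}

\subsection{The criterion}
We use the following theorem of Raghunathan \cite{Rag}, which extends results of Tits and Vaserstein. Let $G$ be simply connected and absolutely almost simple over a number field, of rank at least two over that field. Let $U^\pm$ be the unipotent radicals of two opposite minimal parabolic subgroups. Then any two $S$-congruence subgroups of $U^+$ and $U^-$ generate an $S$-arithmetic subgroup of $G$.

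\begin{theoA}
Let $H=(x,x^*)$ and $H'$ be linked hyperbolic pairs. Suppose that $\Gamma x$ spans $\LL$, and that $\Gamma$ is generated by elements each of which fixes $H$ or $H'$ pointwise. Then $\Gamma\cap SU(\LL)$ has finite index in the stabilizer of the lattice in $SU(\LL)$.
\end{theoA}

\begin{proof}
Set $Y(H)=H\oplus\big(H^\perp\cap\MM(x)\cap\MM(x^*)\big)$. We first show that any two linked pairs satisfy $Y(H)=Y(H')$.

Both sides contain $H\oplus H'$. Let $w\in Y(H)$ be orthogonal to $H\oplus H'$, and let $y$ be either vector of the pair $H'$. Choose $g\in\Gamma\cap U(x)$ with $p_x(g)=Nw$. It fixes $y$, so it preserves $\MM(y)$. Thus $\MM(y)$ contains $x$, $x^*$ and
$$gx^*\in x^*-N\la x^*,x\ra w+\KK x .$$
It follows that $w\in\MM(y)$. This gives $Y(H)\subset Y(H')$, and equality follows by symmetry.

Each of the given generators preserves $Y(H)$ or $Y(H')$. This submodule is therefore $\Gamma$-invariant, and equals $\LL$.

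So $p_x(\Gamma\cap U(x))$ contains an $\OO_\KK$-lattice of $x^\perp/\KK x$. The commutator of two elements of $U(x)$ with images $w$ and $w'$ is the transvection with parameter $\pm(\la w,w'\ra-\la w',w\ra)$. Taking $w$ and $w'$ in $H'$, we see that $\Gamma\cap U(x)$ has finite index in the $S$-integral points of $U(x)$. The same holds for $x^*$.

Now let $H''$ be any hyperbolic pair orthogonal to $H$. The Eichler transformations just obtained show that $H''$ is linked to $H$. Hence $Y(H'')=\LL$, and the previous paragraph applies to the two vectors of $H''$.

Complete $H$ to a maximal orthogonal family of hyperbolic pairs. For a maximal split torus adapted to this family, every root subgroup of $SU(\LL)$ lies in $U(z)$ for some vector $z$ of the family. So $\Gamma$ contains $S$-congruence subgroups of $U^+$ and $U^-$. The rank is at least two because of $H$ and $H'$, and Raghunathan's theorem concludes.
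\end{proof}

In the applications, $H$ is supported on strands $1,\dots,k$ and $H'$ on strands $k+2,\dots,2k+1$. Here ``supported'' means that all other tensor factors are $e_0$. Then $\sigma_a$ fixes $H$ for $a>k$, and fixes $H'$ for $a\leq k$.

\section{Brunnian braids of cables}

In this section $t\neq\pm1$ and $n\geq2md+3$. Regularity is not assumed.

\subsection{Cables}
A \emph{cable} is a block of $d$ consecutive strands. It carries the module $C=M^{\otimes d}$. Let $\epsilon_1,\dots,\epsilon_d$ be the standard basis in weight one, and put
$$
r=\sum_{a=1}^dq^{a-1}\epsilon_a=\frac{F\vac}{1-q}.
$$
Let $\varphi$ be the linear form on $C$ with $\varphi(\epsilon_a)=1$ that vanishes in all other weights. In weight one, $Ex=\varphi(x)\vac$. Since $q^d=1$, we have $\varphi(r)=0$. By \eqref{R}, the vector $r$ is $B_d$-invariant, and the $B_d$-invariant linear forms in weight one are the multiples of $\varphi$.

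Let $C_0$ be the span of the $F^{(j)}\vac$ for $j\geq0$, and $C_+$ the span of those with $j\geq1$. By (F1), both are stable under $E$ and the $F^{(j)}$. Formula (F2) has the following consequences.

\begin{enumerate}
\item[(a)] Crossings of a cable with other blocks preserve $C_0$ and $C_+$. On the line $C_0/C_+$ they are the plain exchange of tensor factors.
\item[(b)] Consider tensor products of the vectors $\vac$ and $r$ on cables and $e_0$ on single strands. A positive crossing exchanges two factors and multiplies by $q^{l|x|}t^{|x||y|}$. The corresponding products of $\varphi$ and of weight-zero coordinate forms are exchanged in the same way, with the inverse scalar.
\item[(c)] Let $A$ be the square of the crossing of two cables, and $\epsilon=\epsilon_1$. Then $A$ fixes $\vac\otimes\vac$, $\vac\otimes r$ and $r\otimes\vac$. Moreover
$$A(r\otimes r)=t^2\,r\otimes r,\qquad A(\vac\otimes\epsilon)=\vac\otimes\epsilon+(1-q)\,r\otimes\vac .$$
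\end{enumerate}
For (b), note that these vectors are singular, and that these forms vanish on the images of the $F^{(j)}$ for $j\geq1$.

\subsection{The action of Brunnian braids}
Group the first $2md$ strands into $2m$ cables. For a set $T$ of $m$ cables, let $r_T$ be the vector with $r$ on the cables of $T$ and weight zero elsewhere. Let $\varphi_T$ be the linear form defined in the same way from $\varphi$. Then $\varphi_T(r_{T'})=0$ for all $T$ and $T'$. The next two lemmas also hold for $m=1$.

\begin{lemma}\label{brun}
A cabled Brunnian braid $\beta$ acts on $W_{n,m}$ as
\begin{equation}\label{form}
1+\sum_Tc_T\,\varphi_T(\,\cdot\,)\,r_{T^c},\qquad c_T\in K .
\end{equation}
\end{lemma}

\begin{proof}
Consider the subquotient in which the $i$-th cable carries $C_0/C_+$. By (a), $\beta$ acts on it as the braid with that cable removed, that is, trivially. So if a basis vector $x$ has weight zero on the $i$-th cable, then $(\beta-1)x$ lies in the subspace where that cable carries $C_+$.

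A basis vector $x$ of weight $m$ has weight zero on at least $m$ cables. The vector $(\beta-1)x$ has positive weight on all of them. It therefore vanishes unless $x$ has weight one on each cable of a set $T$ of size $m$. In that case it is a multiple of $r_{T^c}$.

Finally, $\beta$ commutes with the braids inside each cable. The coefficient of $r_{T^c}$ is thus an invariant linear form, and so a multiple of $\varphi_T$.
\end{proof}

\begin{lemma}\label{nonzero}
For some cabled Brunnian braid, one of the $c_T$ is nonzero.
\end{lemma}

\begin{proof}
We argue by induction on $m$. For $m=1$ take $A$.

Let $\beta$ be a solution on the first $2m-2$ cables, with $c=c_T\neq0$. By (b), we may conjugate it so that the cable $2m-2$ is not in $T$. Write $A_i$ for $A$ acting on the cables $i$ and $i+1$, and put
$$\gamma=A_{2m-2}A_{2m-1}A_{2m-2}^{-1}.$$
Removing one of the first $2m-2$ cables kills $\beta$. Removing one of the last two kills $\gamma$. So the commutator of $\beta$ and $\gamma$ is Brunnian, and it remains to show that it acts nontrivially in weight $m$.

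On the first $2m-2$ cables, let $x$ have $\epsilon$ on the cables of $T$ and $\vac$ on the others. Then $\beta x=x+c\,r_{T^c}$. Put $y=\vac\otimes\epsilon$ and $y'=(1-q)\,r\otimes\vac$. By (c),
$$
\gamma(x\otimes y)=x\otimes(y+y'),\qquad \gamma(r_{T^c}\otimes y)=r_{T^c}\otimes(y+t^2y').
$$
Hence $(\beta\gamma-\gamma\beta)(x\otimes y)=c\,(1-t^2)\,r_{T^c}\otimes y'$, which is nonzero.
\end{proof}

\subsection{Elements of rank two}
Let $T_1$ be the set of the first $m$ cables and $T_2$ its complement. Write $\ell_i=r_{T_i}$ and $\varphi_i=\varphi_{T_i}$, and put
$$
u(a,b)=1+a\,\varphi_1(\,\cdot\,)\,\ell_2+b\,\varphi_2(\,\cdot\,)\,\ell_1 .
$$
Let $\mathcal A\subset K\times K$ be the ring generated by $(q,q^{-1})$ and $(t,t^{-1})^{\pm1}$.

\begin{proposition}\label{ranktwo}
The pairs $(a,b)$ for which $u(a,b)$ is the action of a braid on $W_{n,m}$ form an $\mathcal A$-module. It contains a pair with $ab\neq0$.
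\end{proposition}

\begin{proof}
The families $(c_T)$ for which \eqref{form} is the action of a braid form an additive group.

Let $Z_i$ be a pure braid of cables and single strands in which the $i$-th cable links the last strand once, all other linking numbers being zero. By (b), conjugation by $Z_i$ multiplies $c_T$ by $q^{-1}$ if $i\in T$, and by $q$ otherwise. Apply to the family of Lemma \ref{nonzero} the operator
$$\prod_{i\in T_1,\ j\in T_2}(Z_i-Z_j),$$
having first arranged by conjugation that $c_{T_1}\neq0$. It kills $c_T$ unless $T$ is $T_1$ or $T_2$. It multiplies $c_{T_1}$ by a power of $q^{-1}-q\neq0$. We obtain a pair with $a\neq0$.

Exchanging $T_1$ and $T_2$ by a braid gives a pair with $b\neq0$. A suitable integral combination of the two has $ab\neq0$.

Conjugation by $Z_j$, for $j\in T_2$, multiplies $(a,b)$ by $(q,q^{-1})$. Conjugation by the crossing of two adjacent cables of $T_2$ multiplies it by $(t,t^{-1})$.
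\end{proof}

Conjugate everything by a braid that moves two single strands between $T_1$ and $T_2$. Then $T_1$ occupies all but the last strand of $D_1=[1,md+1]$, and $T_2$ all but the last strand of $D_2=[md+3,2md+3]$.

By (b), some braid $g_i$ on the strands of $D_i$ shifts the cables of $\ell_i$ and $\varphi_i$ one strand to the right. Call the results $\ell_i^*$ and $\varphi_i^*$. Then
\begin{equation}\label{pair}
\varphi_i(\ell_i^*)=(1+q+\dots+q^{d-2})^m\neq0,\qquad \varphi_i^*(\ell_i)=(q+\dots+q^{d-1})^m\neq0 .
\end{equation}
All other values of these four forms on these four vectors are zero.

\subsection{The principal composition factor}
Let $V'\subset V_{n,m}$ be the submodule generated by the singular vector $\ell_1$. Let $V''$ be the largest submodule of $V'$ killed by $\varphi_1$, and put $L=V'/V''$. By \eqref{pair}, $L\neq0$.

\begin{theoB}
The module $L$ is absolutely irreducible. It is the only composition factor of $V_{n,m}$ on which cabled Brunnian braids act nontrivially, and it has arithmetic image.
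\end{theoB}

\begin{proof}
Fix $u=u(a,b)$ in the image of $B_n$, with $ab\neq0$.

\emph{Irreducibility.} Over any extension of $K$, a submodule of $V'$ not contained in $V''$ has a vector $x$ with $\varphi_1(x)\neq0$. Then $(Z_1-q)(u-1)x$ is a nonzero multiple of $\ell_2$, which generates $V'$.

\emph{Uniqueness.} Up to scalars, all the $r_T$ and $\varphi_T$ are translates of $\ell_1$ and $\varphi_1$. By Lemma \ref{brun}, cabled Brunnian braids therefore act trivially on $V''$ and on $V_{n,m}/V'$. The element $u$ is a product of conjugates of such braids, and it moves the class of $\ell_1^*$ in $L$.

\emph{The unitary case.} By (F4), $L^*$ is a composition factor of $V_{n,m}(q^{-1},t^{-1})$. By the uniqueness just proved, it is the Galois conjugate of $L$. So $L$ has an invariant nondegenerate sesquilinear form. By Schur's lemma and Hilbert's Theorem 90, it can be scaled to be Hermitian. Put $\KK=K$ and $\LL=L$.

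Since $u$ is unitary, the forms $\la\,\cdot\,,\ell_1\ra$ and $\la\,\cdot\,,\ell_2\ra$ span the same plane as $\varphi_1$ and $\varphi_2$. Comparing eigenvalues of $Z_1$ shows that $\la\,\cdot\,,\ell_i\ra$ is proportional to $\varphi_i$. The ring $\mathcal A$ is identified with $\Z[q,t^{\pm1}]$, which has finite index in $\OO_\KK=\OO$.

\emph{The linear case.} Put $\KK=K\times K$ and $\LL=L\oplus L^*$. Replace $\ell_i$ by $(\ell_i,\varphi_i)$ and $\ell_i^*$ by $(\ell_i^*,\varphi_i^*)$. The algebra $\mathcal A\otimes\Q$ surjects onto both factors of $\KK$ and is not the graph of an automorphism. So it equals $\KK$, and $\mathcal A$ has finite index in $\OO_\KK=\OO\times\OO$.

\emph{Conclusion.} In both cases $H_i=(\ell_i,\ell_i^*)$, for $i=1,2$, are orthogonal hyperbolic pairs by \eqref{pair}. By Proposition \ref{ranktwo}, the image of $B_n$ contains $\varepsilon(\ell_2,\ell_1;N\OO_\KK)$ for some $N\geq1$. Conjugating by $g_1$, $g_2$ and $g_1g_2$ shows that $H_1$ and $H_2$ are linked. The orbit of $\ell_1$ spans $\LL$ by irreducibility, and every $\sigma_a$ fixes $H_1$ or $H_2$. Theorem A applies.
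\end{proof}

This proves Theorem \ref{t2}. Under the hypotheses of Theorem \ref{t3}, Proposition \ref{irr} gives $L=V_{n,2}$, and that theorem follows.

For Theorem \ref{t4}, take $t=q^{-1}$. By \eqref{R}, the tensors in $e_0$ and $e_1$ then span a submodule. Its part of weight $j$ is the permutation module of the Hecke algebra of shape $(n-j,j)$. The composition factors of this module are among the $D^{(n-i,i)}$ with $i\leq j$, and $D^{(n-j,j)}$ does occur. The part of weight $m$ contains $V'$. The proof of Lemma \ref{brun} shows that cabled Brunnian braids act trivially in weights less than $m$. Hence $L=D^{(n-m,m)}$.

\section{A bound independent of the degree}

We now assume the hypotheses of Theorem \ref{t1}. In particular $t^i$ is not a power of $q$ for $1\leq i\leq m^4$. Let $N$ be a common multiple of the orders of $q$ and $t$.

The specialization is regular. Lemma \ref{split} applies to $W_{k,j}$ for all $k$ if $2\leq j\leq m$, and for $q^k\neq1$ if $j=1$. By Proposition \ref{irr}, $V_{k,m}$ is absolutely irreducible for all $k\geq2$. By (F4), it carries an invariant nondegenerate Hermitian form.

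\subsection{The twist around two cables}

\begin{lemma}\label{nu}
Let $1+\nu$ be the action on $C\otimes C$ of the $N$-th power of the full twist on $2d$ strands. Then $\nu=0$ in weight $0$. In weight $j$, for $1\leq j\leq m$, $\nu$ is a nonzero multiple of $F^jE^j$. In these weights $\nu$ has image in $C_0\otimes C_0$ and vanishes on $C_0\otimes C_0$.
\end{lemma}

\begin{proof}
By (F3), $\nu$ kills all singular vectors. In weight one, the full twist on $k$ strands equals $q^k+FE$, as one sees generically from (F1) and (F3). Since $q^{2d}=1$, we get $\nu=NFE$ in weight one.

The operator $\nu$ commutes with $F$. By Lemma \ref{split}, its image in weight $j$ is therefore spanned by $F^j\vac$. Write $\nu(y)=\psi(y)F^j\vac$ and apply $E^{j-1}$. This gives
$$NFE^jy=\psi(y)\,E^{j-1}F^j\vac .$$
By (F1), $E^{j-1}F^j\vac$ is a nonzero multiple of $F\vac$. This proves the formula for $\nu$.

Finally, $C_0\otimes C_0$ contains $\vac$ and is stable under $E$ and $F$, and its part of weight one is singular.
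\end{proof}

\subsection{Separation of eigenvalues}
Arrange the first $2d+4$ strands as two single strands, two cables, and two single strands. Let $D_1$ and $D_2$ be the two halves, each of $d+2$ strands. Let $D_i'\subset D_i$ consist of the cable and the adjacent single strand. Let $\tau_i$ and $\tau_i'$ be the full twists on $D_i$ and $D_i'$. These four braids commute.

For $k=d+1$ and $k=d+2$, Lemma \ref{split} decomposes $M^{\otimes k}$, in weights at most $m$, into the orthogonal summands $\bigoplus_sF^sV_{k,j}$. We call $j$ the \emph{depth} of the summand. The $d$-th power of the full twist acts in depth $j$ by $z^{j(j-1)}$, where $z=t^d$.

Thus $W_{n,m}$ decomposes according to the depths $j_i$ on $D_i$ and $a_i$ on $D_i'$. These satisfy $a_i\leq j_i$ and $j_1+j_2\leq m$. The part where $j_i=m$ is the copy $V_i\subset V_{n,m}$ of $V_{d+2,m}$ supported on $D_i$. Let $P_i$ be the projection onto the part where $(j_i,a_i)=(m,2)$.

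\begin{proposition}\label{ranktwobis}
There are nonzero vectors $\ell_i\in V_i$ and nonzero scalars $a,b$ such that
$$u=1+a\,(\,\cdot\,|\,\ell_1)\,\ell_2+b\,(\,\cdot\,|\,\ell_2)\,\ell_1$$
is the action of a braid and $(u-1)^2=0$.
\end{proposition}

\begin{proof}
Let $\nu$ act on the two cables. The subspace of $W_{n,m}$ in which both cables carry $C_0$ is stable under the four twists. By Lemma \ref{nu}, it contains the image of $\nu$ and is killed by $\nu$. So the conjugates of $\nu$ under these twists have pairwise zero products. For every integral combination $\nu'$ of them, $1+\nu'$ is the action of a braid.

Let $X_i$ and $Y_i$ denote conjugation by $\tau_i^d$ and $(\tau_i')^d$, and let $h=m(m-1)/2$. Take
$$
\nu'=\prod_{i=1,2}\Big((Y_i-1)\sum_{k=0}^{N-1}(X_iY_i^{-h})^k\Big)\,\nu .
$$
Consider the component of $\nu$ from depths $(j_i,a_i)$ to depths $(j_i',a_i')$. The operators $X_i$ and $Y_i$ multiply it by $z^{\alpha_i}$ and $z^{\beta_i}$, where
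$$\alpha_i=j_i'(j_i'-1)-j_i(j_i-1),\qquad \beta_i=a_i'(a_i'-1)-a_i(a_i-1).$$
Both numbers are even and at most $2h$ in absolute value. The order of $z$ exceeds $m^4\geq2h+2h^2$. So the component is multiplied in $\nu'$ by a nonzero scalar exactly when $\beta_i\neq0$ and $\alpha_i=h\beta_i$ for $i=1,2$.

This forces $|\alpha_i|=2h$ and $|\beta_i|=2$. For each $i$, one of $j_i$ and $j_i'$ is then $m$. Hence $(j_1,j_2;j_1',j_2')$ is $(m,0;0,m)$ or $(0,m;m,0)$. Wherever the depth on $D_i$ is $m$, the depth on $D_i'$ is $2$. So $\nu'$ is a combination of $P_2\nu P_1$ and $P_1\nu P_2$ with nonzero coefficients.

Let $f_i$ be the vector with $F^m\vac$ on the $i$-th cable and weight zero elsewhere, and put $\ell_i=P_if_i$. Let $y$ be supported on $D_1$. Since $\nu$ leaves the single strands alone, only the component of $y$ supported on the first cable contributes to $P_2\nu y$. By Lemma \ref{nu}, $P_2\nu y=c\,(y|f_1)\,\ell_2$ for a constant $c\neq0$. As $P_1$ is self-adjoint,
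$$P_2\nu P_1=c\,(\,\cdot\,|\,\ell_1)\,\ell_2 .$$
The same argument computes $P_1\nu P_2$.

It remains to see that $\ell_2\neq0$; the case of $\ell_1$ is symmetric. On $D_2'$, the vector $E^{m-2}(F^m\vac\otimes e_0)$ is a nonzero multiple of $F^2\vac\otimes e_0$. By Lemma \ref{split}, it has a nonzero component of depth $2$. Since $E$ preserves depth, the depth $2$ component $y$ of $F^m\vac\otimes e_0$ is nonzero. By Lemma \ref{split} again, $y\otimes e_0$ has a nonzero component of depth $m$ on $D_2$. This component is $\ell_2$.
\end{proof}

\subsection{Arithmeticity}

\begin{lemma}\label{field}
For $k\geq4$, every nonzero vector generates $V_{k,m}$ as a $\Q[B_k]$-module.
\end{lemma}

\begin{proof}
By \eqref{proj}, the eigenvalue $\mu_j$ of $\sigma_1$ has multiplicity $\binom{k-3+m-j}{m-j}$. These multiplicities are pairwise distinct. An automorphism of the cyclotomic field $K$ that fixes the character must therefore fix $\mu_1=-q$ and $\mu_2=q^2t$. So the traces generate $K$. The representation is absolutely irreducible, so the image of $\Q[B_k]$ contains the field of traces as scalars. The lemma follows.
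\end{proof}

\begin{theoC}
Under the hypotheses of Theorem \ref{t1}, $V_{n,m}$ has arithmetic image.
\end{theoC}

\begin{proof}
The subspace $V_i$ is an eigenspace of the unitary operator $\tau_i$, which has finite order. Its eigenvalue is different from $1$, while $\tau_i$ fixes $V_{3-i}$ pointwise. So $V_1$ and $V_2$ are nondegenerate and orthogonal for the Hermitian form. The linear form $(\,\cdot\,|\,\ell_i)$ vanishes on the other eigenspaces of $\tau_i$. It is therefore equal to $\la\,\cdot\,,\ell_i'\ra$ for some nonzero $\ell_i'\in V_i$.

Take $u$ from Proposition \ref{ranktwobis}. It is unitary and $(u-1)^2=0$, so $u-1$ is skew-Hermitian. Its image, spanned by $\ell_1$ and $\ell_2$, is thus totally isotropic and contains $\ell_1'$ and $\ell_2'$. It follows that $\ell_i'$ is proportional to $\ell_i$, and that $u=\varepsilon(\ell_2,\ell_1;c)$ for some $c\neq0$.

The braids on $D_2$ fix $\ell_1$. Conjugating $u$ by them and using Lemma \ref{field}, we get $V_2\subset\MM(\ell_1)$. Hence $V_2\subset\MM(g\ell_1)$ for every braid $g$ on $D_1$. The same holds with the indices exchanged.

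Since $V_i$ is irreducible and nondegenerate, some braid $g_i$ on $D_i$ satisfies $\la\ell_i,g_i\ell_i\ra\neq0$. The hyperbolic pairs $(\ell_1,g_1\ell_1)$ and $(\ell_2,g_2\ell_2)$ are then linked.

Finally, apply the braid that moves strand $2d+5$ between $D_1$ and $D_2$. By (F2), it can be chosen to fix $V_1$ and to shift $V_2$ one strand to the right. Every $\sigma_a$ fixes one of the two resulting linked pairs, and $V_{n,m}$ is irreducible. Theorem A concludes.
\end{proof}

\end{document}
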